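\documentclass[a4paper, reqno, 10pt]{amsart}

\usepackage{amsmath, amssymb, xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\QHD}{\(\mathbb{Q}\)HD\xspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-rational singularities with QHD fillings]{Non-rational surface singularities with symplectic rational homology disk fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brieskorn spheres \(\Sigma(2,3,7)\) and \(\Sigma(2,3,13)\), with their canonical contact structures, bound Liouville domains with the rational homology of a disk. Thus a singularity need not be rational for its link to have a symplectic rational homology disk filling. We also classify the triangle singularities whose links have such a filling. There are four topological types, and in none of them can the filling be Stein.
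\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let \(Y\) be the link of a normal complex surface singularity. The complex tangencies of \(Y\) form its \emph{canonical contact structure} \(\xi\), which is determined up to contactomorphism by the oriented manifold \(Y\); see Caubel--N\'emethi--Popescu-Pampu~\cite{CNP}. A \emph{symplectic filling} of \((Y,\xi)\) is a compact connected symplectic 4-manifold \((W,\omega)\) with boundary \(Y\), together with a primitive \(\lambda\) of \(\omega\) near \(Y\), such that the vector field dual to \(\lambda\) points outward and \(\xi=\ker(\lambda|_Y)\). It is a \emph{Liouville filling} if \(\lambda\) is a primitive of \(\omega\) on all of \(W\). Every Stein filling is a Liouville filling. We call \(W\) a \emph{rational homology disk filling} (\QHD filling) if its reduced rational homology vanishes.

These fillings are the pieces used in the rational blow-down of Fintushel--Stern~\cite{FS97} and in its symplectic generalizations. The classical examples are Milnor fibers with Milnor number zero, and by Durfee~\cite{Durfee} only rational singularities have such Milnor fibers. For cyclic quotient singularities, Lisca~\cite{Lisca} showed that allowing symplectic fillings produces no further links. Stipsicz--Szab\'o--Wahl~\cite{SSW} restricted the possible resolution trees with all weights at most \(-2\), and Bhupal--Stipsicz~\cite{BS} classified the star-shaped ones. Beke--Plamenevskaya--Starkston~\cite{BPS} later found Stein \QHD fillings which do not come from smoothings. To our knowledge, no non-rational example has been found.

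The question has received the most attention for Brieskorn homology spheres. Gompf~\cite{Gompf13} conjectured that no nontrivial Brieskorn sphere bounds a Stein domain in \(\C^2\), and Mark--Tosun~\cite{MT} proved that none is a hypersurface of contact type in \(\R^4\). This leads to the problem of whether any nontrivial Brieskorn sphere has a symplectic \QHD filling. Etnyre--Ozbagci--Tosun~\cite{EOT} excluded many cases. For the canonical contact structure, Alfieri--Cavallo--Matkovi\v{c}~\cite{ACM} excluded all of them except \(\Sigma(3,4,5)\), \(\Sigma(2,5,7)\), and the spheres \(\Sigma(2,3,6k+1)\).

We show that such fillings exist. Recall that \(\Sigma(2,3,6k+1)\) is the link of \(x^2+y^3+z^{6k+1}=0\), a singularity of geometric genus \(k\).

\begin{theorem}\label{thm:main}
For \(k=1,2\), the canonical contact structure on \(\Sigma(2,3,6k+1)\) has a Liouville rational homology disk filling \(W\) with \(H_1(W;\Z)\simeq(\Z/2)^k\).
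\end{theorem}

The first of these two manifolds is also the link of a triangle singularity. Let \(2\le p\le q\le r\) be integers with \(1/p+1/q+1/r<1\). A \emph{triangle singularity of type \((p,q,r)\)} is a normal surface singularity whose minimal good resolution has four exceptional curves, all rational: a \((-1)\)-curve, and three disjoint curves of self-intersections \(-p,-q,-r\), each meeting it once. These singularities have geometric genus one. For this class we obtain a complete answer.

\begin{theorem}\label{thm:triangle}
Let \((Y,\xi)\) be the link of a triangle singularity of type \((p,q,r)\). The following are equivalent:
\begin{enumerate}
\item \((Y,\xi)\) has a symplectic \QHD filling;
\item \((Y,\xi)\) has a Liouville \QHD filling;
\item \((p,q,r)\) is one of \((2,3,7)\), \((2,4,6)\), \((3,3,6)\), \((4,4,4)\).
\end{enumerate}
In no case does \((Y,\xi)\) have a Stein \QHD filling.
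\end{theorem}

The five resolution graphs occurring in these theorems have central weight \(-1\), so they lie outside the classification of \cite{BS}. Each of them gives a symplectic rational blow-down.

\begin{corollary}\label{cor:blowdown}
Let \(\Gamma\) be the minimal good resolution graph of \(x^2+y^3+z^{13}=0\), or of a triangle singularity as in Theorem~\ref{thm:triangle}(3). Suppose that a closed symplectic 4-manifold contains symplectic spheres which meet positively and \(\omega\)-orthogonally according to \(\Gamma\). Then a neighborhood of these spheres can be replaced by a rational homology disk so that the symplectic form on the complement extends.
\end{corollary}

Smooth rational homology disks bounded by the two Brieskorn spheres were constructed by Fintushel--Stern~\cite{FS84} for \(\Sigma(2,3,7)\), and by Akbulut--Kirby~\cite{AK} for \(\Sigma(2,3,13)\). Our fillings are not Stein, so they do not contradict Gompf's conjecture. We do not decide whether \(\Sigma(2,3,13)\) has a Stein \QHD filling, or whether the other Brieskorn spheres left by \cite{ACM} have symplectic ones.

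\begin{remark*}
Etnyre--Golla~\cite{EG} studied exact fillings of \(\Sigma(2,3,7)\) using the Calabi--Yau caps of Li--Mak--Yasui~\cite{LMY}. As we recall it, their statement gives \(H_1=0\) for every such filling. We have not been able to recheck its wording, but in that form it needs an exception for the filling of Theorem~\ref{thm:main}. The complement of the Milnor fiber in a K3 surface has \(b_2=10\) and signature \(-8\), so its union with our filling has the Betti numbers of an Enriques surface. Our filling is not spin, and Rokhlin's theorem does not exclude it.
\end{remark*}

\subsection{Outline of the proof}

A cusp singularity is determined by a lattice \(M\) in a real quadratic field and a totally positive unit \(u\) preserving \(M\). Suppose that \(u=\eps^2\), where \(\eps\) is a unit of norm \(-1\) which also preserves \(M\). In Section~\ref{sec:cusps} we fill the link of such a cusp by a Liouville domain \(N\), which is a Lagrangian torus bundle over the M\"obius band. It satisfies
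\[
 \chi(N)=0,\qquad H_1(N,\partial N;\Z)\simeq\Z/2.
\]

We then deform a singularity of Milnor number \(\mu\) to a surface whose singular points are \(k\) cusps of this kind, with Milnor numbers \(\mu_1,\dots,\mu_k\). Replacing a neighborhood of each cusp by the corresponding domain \(N\) gives a Liouville filling \(W\) of the original link. In Section~\ref{sec:gluing} we prove that
\[
 \chi(W)=1+\mu-\sum_{j=1}^k(\mu_j+1),
\]
and that \(b_1(W)=b_3(W)=0\) if the link is a rational homology sphere. In Section~\ref{sec:deformations} we write down five deformations with \(\mu=12k\) and all \(\mu_j=11\). For these, \(W\) is a rational homology disk. The obstructions in Theorem~\ref{thm:triangle} are proved in Section~\ref{sec:fillings}.

Several ingredients are known. The domain \(N\) is double covered by the Liouville domain with disconnected boundary of Geiges~\cite{Geiges} and Mitsumatsu~\cite{Mitsumatsu}, which Massot--Niederkr\"uger--Wendl~\cite{MNW} described in terms of number fields. Kasuya~\cite{Kasuya} identified its boundary components with cusp links. Dividing by a unit of norm \(-1\) is also how half Inoue surfaces arise; see Nakamura~\cite{Nakamura}. Smoothly, our construction for \(\Sigma(2,3,7)\) follows the pattern of Fintushel--Stern~\cite{FS84} and Akbulut--Larson~\cite{AL}, who start from a rational homology circle bounded by zero surgery on the figure-eight knot.

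\section{Liouville fillings of cusp links}
\label{sec:cusps}

We recall the arithmetic description of cusps and use it to construct the domains \(N\). For a real function \(\psi\) on a complex manifold, put \(d^c\psi=-d\psi\circ J\). If \(\psi\) is strictly plurisubharmonic, then \(dd^c\psi\) is a K\"ahler form, and the Liouville vector field of \(d^c\psi\) is the gradient of \(\psi\). On a regular level set of \(\psi\), the kernel of \(d^c\psi\) is the field of complex tangencies.

\subsection{Cusp singularities}

Let \(\mathbb{K}\subset\R\) be a real quadratic field, with conjugation \(a\mapsto a'\). Let \(M\subset\mathbb{K}\) be a free abelian subgroup of rank two, and let \(u>1\) be a unit with \(uu'=1\) and \(uM=M\). Write \(z_j=x_j+iy_j\) for the coordinates on the product \(\mathbb{H}^2\) of two upper half-planes. The group \(M\rtimes u^{\Z}\) acts freely and properly on \(\mathbb{H}^2\), by the maps
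\[
 (z_1,z_2)\mapsto(u^nz_1+a,\;u^{-n}z_2+a'),\qquad a\in M,\quad n\in\Z.
\]
Adding one point to the quotient gives the \emph{cusp} \(C(M,u)\), a normal surface singularity. The invariant function
\[
 \rho=\frac{1}{y_1y_2}
\]
extends continuously by zero to that point. The sets \(\{\rho\le c\}\) form a basis of neighborhoods of the point, and each is a cone over its boundary; see Hirzebruch~\cite[\S2]{Hirzebruch}. Away from the singular point, \(\rho=\exp(-\log y_1-\log y_2)\) is strictly plurisubharmonic, and
\begin{equation}\label{eq:dc-rho}
 d^c\rho=\rho\left(\frac{dx_1}{y_1}+\frac{dx_2}{y_2}\right).
\end{equation}

The exceptional divisor of the minimal resolution of a cusp is a cycle of \(m\) rational curves. We record it by the sequence \((b_0,\dots,b_{m-1})\), where the self-intersections are \(-b_i\) if \(m\ge2\). If \(m=1\), the single nodal curve has self-intersection \(2-b_0\). We use the following three results.

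\begin{enumerate}
\item[(C1)] Suppose that \(b_i\ge2\) for all \(i\), and that some \(b_i\ge3\). Let \(w_i>1\) be the real numbers satisfying \(w_i=b_i-1/w_{i+1}\), with indices modulo \(m\). Then \(M=\Z+\Z w_0\) and \(u=w_0\cdots w_{m-1}\) define a cusp with cycle \((b_0,\dots,b_{m-1})\); see \cite[\S2]{Hirzebruch}.

\item[(C2)] Cusps are taut: a normal surface singularity with the resolution graph of a cusp is isomorphic to that cusp; see Laufer~\cite{Laufer}.

\item[(C3)] For \(1/p+1/q+1/r<1\), the germ \(T_{p,q,r}\) defined by \(x^p+y^q+z^r+xyz=0\) is a cusp with Milnor number \(p+q+r-1\). The cycles of \(T_{2,3,7}\), \(T_{2,4,6}\), \(T_{3,3,6}\), \(T_{4,4,4}\) are \((3)\), \((4,2)\), \((5,2,2)\), \((3,3,3)\), respectively; see Karras~\cite{Karras}.
\end{enumerate}

We call a singularity a \emph{square cusp} if it is isomorphic to \(C(M,\eps^2)\), where \(\eps>1\) is a unit with \(\eps\eps'=-1\) and \(\eps M=M\).

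\begin{lemma}\label{lem:square}
The singularities \(T_{2,3,7}\), \(T_{2,4,6}\), \(T_{3,3,6}\), and \(T_{4,4,4}\) are square cusps with Milnor number \(11\).
\end{lemma}

\begin{proof}
The Milnor numbers are given by (C3). The first three cycles are \((m+2,2,\dots,2)\), of length \(m=1,2,3\). Let \(\eps>1\) be the root of \(\eps^2=m\eps+1\), which is a unit of norm \(-1\). Put
\[
 w_{m-j}=\frac{(j+1)\eps+1}{j\eps+1}\qquad(0\le j\le m-1),
\]
so that \(w_0=w_m=\eps+1\). These numbers exceed one, and \(w_i=2-1/w_{i+1}\) for \(1\le i\le m-1\). Moreover \(w_1=\eps/(\eps-1)\), and hence
\[
 m+2-\frac{1}{w_1}=m+1+\frac{1}{\eps}=\eps+1=w_0.
\]
The product of the \(w_i\) telescopes to \(m\eps+1=\eps^2\). By (C1) and (C2), the cusp is \(C(\Z[\eps],\eps^2)\).

For the cycle \((3,3,3)\), let \(\varphi=(1+\sqrt5)/2\). Then every \(w_i\) equals \(\varphi+1=\varphi^2\), and the cusp is \(C(\Z[\varphi],\varphi^6)\). We take \(\eps=\varphi^3\), which has norm \(-1\).
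\end{proof}

\subsection{Torus bundles over the M\"obius band}

\begin{proposition}\label{prop:cusp-filling}
Let \(C(M,\eps^2)\) be a square cusp, and let \(c>0\). There is a compact connected Liouville domain \((N,\lambda_N)\) and a diffeomorphism from \(\{\rho=c\}\) to \(\partial N\) which pulls \(\lambda_N\) back to the restriction of \(d^c\rho\). Moreover,
\[
 \chi(N)=0,\qquad H_1(N,\partial N;\Z)\simeq\Z/2.
\]
\end{proposition}

\begin{proof}
Embed \(M\) as a lattice in \(\R^2\) by \(a\mapsto(a,a')\), and let \(T=\R^2/M\), with coordinates \(x_1,x_2\). Put
\[
 \widetilde N=T\times\{(p_1,p_2)\in\R^2: p_1>0,\ |p_1p_2|\le1\},
 \qquad
 \lambda=p_1\,dx_1+p_2\,dx_2.
\]
The form \(d\lambda\) is symplectic. Since \(\eps M=M\), the formula
\[
 \beta(x_1,x_2,p_1,p_2)=(\eps x_1,\;\eps'x_2,\;p_1/\eps,\;p_2/\eps')
\]
defines a diffeomorphism of \(\widetilde N\), and \(\beta^*\lambda=\lambda\).

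The functions \(\tau=\log p_1\) and \(s=p_1p_2\) identify \(\widetilde N\) with \(T\times\R\times[-1,1]\). Since \(\eps\eps'=-1\), the map \(\beta\) acts on the last two factors by
\[
 (\tau,s)\mapsto(\tau-\log\eps,\,-s).
\]
Thus \(\beta\) generates a free, proper, and cocompact action. Its quotient \(N\) is a compact \(T\)-bundle over the M\"obius band, so \(\chi(N)=0\). The form \(\lambda\) descends to \(N\). Its Liouville vector field is \(v=p_1\partial_{p_1}+p_2\partial_{p_2}\), and \(ds(v)=2s\). Hence \(v\) points outward along \(s=\pm1\), and \((N,\lambda)\) is a Liouville domain.

The map \(\beta\) exchanges the two boundary components of \(\widetilde N\). Therefore
\[
 \partial N=\bigl(T\times\{p_1>0,\ p_1p_2=1\}\bigr)/\langle\beta^2\rangle.
\]
On the level set \(\{\rho=c\}\) of the cusp, put \(p_j=c^{-1/2}/y_j\). Then \(p_1p_2=1\), and the action of \(\eps^2\) on \(\mathbb{H}^2\) becomes the action of \(\beta^2\). This identifies \(\{\rho=c\}\) with \(\partial N\). By \eqref{eq:dc-rho}, the restriction of \(d^c\rho\) becomes \(c^{3/2}\lambda\), so we take \(\lambda_N=c^{3/2}\lambda\).

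Finally, \(N\) deformation retracts onto the hypersurface \(\{s=0\}\), and the connected manifold \(\partial N\) is a double cover of this hypersurface. The image of \(\pi_1(\partial N)\) therefore has index two in \(\pi_1(N)\), which gives \(H_1(N,\partial N;\Z)\simeq\Z/2\).
\end{proof}

\section{Fillings from deformations to square cusps}
\label{sec:gluing}

Throughout this section, \(f_t\in\C[x,y,z]\) depends polynomially on \(t\), and \(f_0\) is weighted homogeneous with an isolated singularity of Milnor number \(\mu\). Put \(X_t=\{f_t=0\}\). We write \(w=(x,y,z)\), and \(B_R\) for the closed ball \(|w|\le R\). Every sphere centered at the origin is transverse to \(X_0\), so the link \((Y,\xi)\) of \(f_0\) is \(X_0\cap\partial B_1\) with its complex tangencies. The following proposition is proved in Subsection~\ref{subsec:homology}.

\begin{proposition}\label{prop:gluing}
Suppose that, for all small \(t\ne0\), the surface \(X_t\cap B_1\) has exactly \(k\ge1\) singular points, and that they are square cusps with Milnor numbers \(\mu_1,\dots,\mu_k\). Then \((Y,\xi)\) has a Liouville filling \(W\) such that
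\begin{equation}\label{eq:chi-W}
 \chi(W)=1+\mu-\sum_{j=1}^k(\mu_j+1),
\end{equation}
and there is an exact sequence
\begin{equation}\label{eq:H1-W}
 H_1(Y;\Z)\to H_1(W;\Z)\to(\Z/2)^k\to0.
\end{equation}
If \(Y\) is a rational homology sphere and \(\mu=\sum_j(\mu_j+1)\), then \(W\) is a rational homology disk.
\end{proposition}

\subsection{A Stein cobordism}

Fix \(t\ne0\) so small that, for \(|t'|\le|t|\), the surface \(X_{t'}\) is smooth along and transverse to all spheres \(|w|=R\) with \(1/2\le R\le2\). By Gray's stability theorem, \(X_t\cap\partial B_1\) with its complex tangencies is contactomorphic to \((Y,\xi)\). The singular points \(P_1,\dots,P_k\) of \(X_t\cap B_2\) lie in the interior of \(B_{1/2}\).

A nearby regular fiber of \(f_t\) in \(B_1\) is a Milnor fiber of \(f_0\). It is obtained from \(X_t\cap B_1\) by replacing a cone neighborhood of each \(P_j\) by its Milnor fiber. Hence
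\begin{equation}\label{eq:chi-Xt}
 \chi(X_t\cap B_1)=1+\mu-\sum_{j=1}^k\mu_j.
\end{equation}

Identify the germ of \(X_t\) at \(P_j\) with a square cusp, and let \(\rho_j\) be the corresponding function \(\rho\). We patch the functions \(\rho_j\) with a perturbation of \(1+|w|^2\).

\begin{lemma}\label{lem:cobordism}
There are constants \(c,\eta>0\), a compact smooth domain \(V\) in the regular part of \(X_t\), and a smooth strictly plurisubharmonic function \(\psi\colon V\to[\eta c,2]\) with the following properties.
\begin{enumerate}
\item The boundary of \(V\) is the union of the regular level sets \(\partial_-V=\{\psi=\eta c\}\) and \(\partial_+V=\{\psi=2\}\).
\item The manifold \(\partial_-V\) is the disjoint union of the sets \(\{\rho_j=c\}\), and \(\psi=\eta\rho_j\) near the \(j\)-th of them.
\item The manifold \(\partial_+V\), with its complex tangencies, is contactomorphic to \((Y,\xi)\).
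\item We have \(\chi(V)=\chi(X_t\cap B_1)-k\).
\end{enumerate}
\end{lemma}

\begin{proof}
Choose \(c_0>0\) so that the neighborhoods \(U_j=\{\rho_j\le c_0\}\) are defined, pairwise disjoint, and contained in the interior of \(B_{1/2}\). Let \(A\) be the compact manifold obtained from \(X_t\cap B_2\) by removing their interiors. For \(\kappa>0\), put
\[
 g(w)=1+|w|^2+\kappa\sum_{j=1}^k\log|w-P_j|^2.
\]
This function is smooth and strictly plurisubharmonic away from the points \(P_j\), and it tends to \(-\infty\) at each of them. On every \(U_j\) the logarithms are negative, so \(g\le5/4\) there.

On \(A\), the function \(g\) converges smoothly to \(1+|w|^2\) as \(\kappa\to0\). We can therefore fix \(\kappa\) so that \(g>1/2\) on \(A\), and so that for all parameters between \(0\) and \(\kappa\) the set \(\{g=2\}\) is a regular level set in the interior of \(A\). Then the subset \(\{g\le2\}\) of \(X_t\cap B_2\), with the points \(P_j\) included, is homeomorphic to \(X_t\cap B_1\). Its boundary is contactomorphic to \((Y,\xi)\) by Gray's theorem.

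Choose a smooth even convex function \(h\colon\R\to\R\) with \(h(a)=|a|\) for \(|a|\ge1/4\), and define the regularized maximum
\[
 H(a,b)=\frac{a+b+h(a-b)}{2}.
\]
The function \(H\) is convex, and its two partial derivatives are nonnegative with sum one. Applied to two smooth strictly plurisubharmonic functions, it therefore gives another one. Also
\[
 \max(a,b)\le H(a,b)\le\max(a,b)+\tfrac18,
\]
with equality on the left when \(|a-b|\ge1/4\).

Fix \(\eta>0\) with \(\eta c_0<1/4\). Define \(\psi=g\) on \(A\), and \(\psi=H(\eta\rho_j,g)\) on \(U_j-\{P_j\}\). Near \(\partial U_j\) we have \(g-\eta\rho_j>1/4\), so the two definitions agree. Thus \(\psi\) is smooth and strictly plurisubharmonic. Since \(g\to-\infty\) at \(P_j\), there is \(c\) with \(0<2c<c_0\) such that \(\psi=\eta\rho_j\) on \(\{0<\rho_j\le2c\}\) for every \(j\).

We have \(\eta\rho_j\le\psi<2\) on \(U_j-\{P_j\}\), and \(\psi>1/2\) on \(A\). Consequently, \(V=\{\eta c\le\psi\le2\}\) is obtained from \(\{g\le2\}\) by removing the \(k\) open cones \(\{\rho_j<c\}\). The four properties follow.
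\end{proof}

\subsection{Gluing and homology}
\label{subsec:homology}

\begin{proof}[Proof of Proposition~\ref{prop:gluing}]
Let \((V,\psi)\) be as in Lemma~\ref{lem:cobordism}. The Liouville vector field of \(d^c\psi\) points inward along \(\partial_-V\) and outward along \(\partial_+V\). Put \(Y_j=\{\rho_j=c\}\), and let \(\alpha_j\) be the restriction of \(d^c\psi=\eta\,d^c\rho_j\) to \(Y_j\).

Let \(N_j\) be the domain of Proposition~\ref{prop:cusp-filling} for the \(j\)-th cusp, with its Liouville form multiplied by \(\eta\). Its boundary, with the induced contact form, is \((Y_j,\alpha_j)\). The Liouville flows identify collars of \(Y_j\) in \(N_j\) and in \(V\) with \((-\delta,0]\times Y_j\) and \([0,\delta)\times Y_j\). In both collars the Liouville form is \(e^{\nu}\alpha_j\), where \(\nu\) is the first coordinate. The forms therefore glue, and
\[
 W=V\cup N_1\cup\dots\cup N_k
\]
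is a Liouville domain with contact boundary \((Y,\xi)\).

After a small perturbation in the interior of \(V\), the function \(\psi\) is Morse and remains strictly plurisubharmonic. Its critical points have index at most two. Using \(-\psi\), we see that \(V\) is obtained from a collar of \(Y\) by attaching handles of index at least two. Hence \(V\) and \(W\) are connected, and \(H_1(Y;\Z)\to H_1(V;\Z)\) is surjective. Excision and Proposition~\ref{prop:cusp-filling} give
\[
 H_1(W,V;\Z)\simeq\bigoplus_{j=1}^kH_1(N_j,\partial N_j;\Z)\simeq(\Z/2)^k.
\]
The homology sequence of the pair \((W,V)\) now gives \eqref{eq:H1-W}. Since \(\chi(N_j)=\chi(Y_j)=0\), we have \(\chi(W)=\chi(V)\), and \eqref{eq:chi-W} follows from \eqref{eq:chi-Xt} and Lemma~\ref{lem:cobordism}(4).

Suppose that \(Y\) is a rational homology sphere. Then \(b_1(W)=0\) by \eqref{eq:H1-W}. Since \(Y\) is connected, the group \(H_3(W;\Q)\simeq H^1(W,Y;\Q)\) injects into \(H^1(W;\Q)\), so \(b_3(W)=0\) as well. Thus \(b_2(W)=\chi(W)-1\), which proves the last assertion.
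\end{proof}

\section{Five explicit deformations}
\label{sec:deformations}

We now give the families to which Proposition~\ref{prop:gluing} will be applied. To recognize their singular points it is enough, by (C2), to compute resolution graphs. For a double point \(x^2+\phi(y,z)=0\), the resolution graph depends only on the equisingularity type of the plane curve \(\phi=0\).

\subsection{Deformations with one cusp}

The four polynomials in the following table define triangle singularities of the indicated types; see Dolgachev~\cite{Dolgachev}. They are Arnold's singularities \(E_{12}\), \(Z_{12}\), \(Q_{12}\), and \(U_{12}\).
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
 (p,q,r) & f_0 & \text{weights of }x,y,z & \text{degree}\\ \hline
 (2,3,7) & x^2+y^3+z^7 & 21,\,14,\,6 & 42\\
 (2,4,6) & x^2+y^3z+yz^4 & 11,\,6,\,4 & 22\\
 (3,3,6) & x^2z+xz^3+y^3 & 6,\,5,\,3 & 15\\
 (4,4,4) & x^2y+xy^2+z^4 & 4,\,4,\,3 & 12
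\end{array}
\end{equation}
For weights \(a_i\) and degree \(d\), the Milnor number is \(\prod_i(d/a_i-1)\). This equals \(12\) in every row.

The adjacencies in the next lemma are classical; see Brieskorn~\cite{Brieskorn} and Ebeling--Takahashi~\cite{ET}. We include a verification, since we also need to know that there are no other singular points.

\begin{lemma}\label{lem:one-cusp}
Let \(f_0\) be the polynomial of type \((p,q,r)\) in \eqref{eq:table}, and put \(f_t=f_0+txyz\). For \(t\ne0\), the origin is the only singular point of \(X_t\), and it is isomorphic to \(T_{p,q,r}\).
\end{lemma}

\begin{proof}
The exponent vectors of the three monomials of \(f_0\) are linearly independent. These monomials have degree \(d\), whereas \(xyz\) has degree \(d-1\). The four exponent vectors of \(f_t\) are therefore affinely independent. Hence the equations
\[
 f_t=x\,\partial_xf_t=y\,\partial_yf_t=z\,\partial_zf_t=0
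\]
force all four monomials to vanish. In every row of \eqref{eq:table}, this forces at least two coordinates to vanish. At such a point \(d(xyz)=0\), so a singular point of \(X_t\) is a critical point of \(f_0\). It must be the origin. We identify this singularity in each case.

\emph{Type \((2,3,7)\).} Completing the square in \(x\) gives the branch curve
\begin{equation}\label{eq:T237}
 y^3-\tfrac{t^2}{4}y^2z^2+z^7=0.
\end{equation}
It is Newton nondegenerate, with vertices \((3,0)\), \((2,2)\), \((0,7)\). Its equisingularity type is therefore independent of \(t\ne0\), and \(t=1\) gives \(T_{2,3,7}\).

\emph{Type \((2,4,6)\).} The branch curve is
\[
 yz\left(y^2-\tfrac{t^2}{4}yz+z^3\right)=0.
\]
It has four smooth branches. The branches \(y=0\) and \(y=4z^2/t^2+\cdots\) have intersection number two, and all other pairs are transverse. The branch curve \(y^4-\frac14y^2z^2+z^6=0\) of \(T_{2,4,6}\) has the same equisingularity type.

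\emph{Type \((3,3,6)\).} Blow up the origin. The exceptional curve \(E\) is the cubic \(x^2z+y^3+txyz=0\), whose only singular point is a node at \([0:0:1]\). The blown-up surface is smooth at the other points of \(E\). In the chart \(x=az\), \(y=bz\), its equation is
\[
 a(a+tb+z)+b^3=0.
\]
This is an \(A_2\) singularity. One more blow-up resolves it, with two \((-2)\)-curves \(F_1,F_2\) corresponding to the planes \(a=0\) and \(a+tb+z=0\). The curve \(E=\{z=0\}\) has two smooth branches there, one tangent to each plane and neither tangent to their common line. Its strict transform \(\widetilde E\) thus forms a cycle with \(F_1\) and \(F_2\). The total transform of \(E\) is \(\widetilde E+F_1+F_2\), and it has degree \(-3\) on \(\widetilde E\). Hence \(\widetilde E^2=-5\), and the cycle is \((5,2,2)\).

\emph{Type \((4,4,4)\).} After blowing up the origin, the exceptional curve is the triangle \(xy(x+y+tz)=0\). Its vertices lie in the chart \(x=az\), \(y=bz\), where the surface is \(ab(a+b+t)+z=0\). The blow-up is therefore smooth. The triangle has degree \(-1\) on each of its sides, so the cycle is \((3,3,3)\).

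The lemma now follows from (C2) and (C3).
\end{proof}

\subsection{A deformation with two cusps}

For \(\Sigma(2,3,13)\), we split a cuspidal fiber of a Weierstrass family into two nodal fibers, and make the equation non-minimal at both of them.

\begin{lemma}\label{lem:two-cusps}
Put \(Q=z^2-t^6\) and
\[
 f_t=x^2+y^3-3t^2Q^4y+2zQ^6.
\]
Then \(f_0=x^2+y^3+2z^{13}\). For \(t\ne0\), the singular points of \(X_t\) are \((0,0,\pm t^3)\), and both are isomorphic to \(T_{2,3,7}\).
\end{lemma}

\begin{proof}
Where \(Q\ne0\), the substitution \(x=Q^3a\), \(y=Q^2b\) turns the equation into
\[
 a^2+b^3-3t^2b+2z=0,
\]
which defines a smooth surface. Where \(Q=0\), we have \(\partial_xf_t=2x\) and \(\partial_yf_t=3y^2\). Thus \((0,0,\pm t^3)\) are the only possible singular points.

Since \(f_{-t}=f_t\), it suffices to consider \((0,0,t^3)\). In the coordinates \(x\), \(v=y-tQ^2\), and \(\zeta=z-t^3\), we have
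\[
 f_t=x^2+v^3+3tQ^2v^2+2\zeta Q^6,
 \qquad Q=\zeta(\zeta+2t^3).
\]
The branch curve is therefore \(v^3+e_1v^2\zeta^2+e_2\zeta^7=0\), where \(e_1,e_2\) are units in \(\C\{\zeta\}\). It is Newton nondegenerate and has the same Newton polygon as \eqref{eq:T237}. By (C2), the singularity is \(T_{2,3,7}\).
\end{proof}

\section{Rational homology disk fillings}
\label{sec:fillings}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The singularity \(x^2+y^3+z^{6k+1}=0\) has Milnor number \(12k\), and its link is an integral homology sphere. For \(k=1\), Lemma~\ref{lem:one-cusp} deforms it to a surface with one singular point, of type \(T_{2,3,7}\). For \(k=2\), after rescaling \(z\), Lemma~\ref{lem:two-cusps} deforms it to a surface with two such points and no others. By Lemma~\ref{lem:square}, these are square cusps with Milnor number \(11\). Proposition~\ref{prop:gluing} gives a Liouville \QHD filling \(W\), and \eqref{eq:H1-W} gives \(H_1(W;\Z)\simeq(\Z/2)^k\).
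\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
Suppose that (3) holds. By \cite{CNP}, we may assume that the singularity is defined by one of the polynomials in \eqref{eq:table}. Its Milnor number is \(12\), and its link is a rational homology sphere. Lemmas~\ref{lem:square} and~\ref{lem:one-cusp} and Proposition~\ref{prop:gluing} give (2), which implies (1).

Suppose that (1) holds. If \(Z\) is a compact almost complex 4-manifold with boundary \(Y\) and complex tangencies \(\xi\), then
\[
 \theta(\xi)=c_1(Z)^2-2\chi(Z)-3\sigma(Z)
\]
depends only on \((Y,\xi)\); see Gompf~\cite[\S4]{Gompf98}. A symplectic filling carries such an almost complex structure, so a \QHD filling gives \(\theta(\xi)=-2\).

We compute \(\theta(\xi)\) again on the minimal good resolution. Let \(E_0\) be its \((-1)\)-curve, and let \(E_1,E_2,E_3\) be the other exceptional curves. Adjunction gives
\[
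 K\equiv-2E_0-E_1-E_2-E_3,\qquad K^2=8-(p+q+r).
\]
Since \(\chi=5\) and \(\sigma=-4\), we obtain \(\theta(\xi)=10-(p+q+r)\). Hence \(p+q+r=12\). The order of \(H_1(Y;\Z)\) is the absolute value of the determinant of the intersection matrix, which is \(pqr-pq-qr-rp\). The possibilities are as follows.
\[
\begin{array}{c|cccccc}
 (p,q,r) & (2,3,7) & (2,4,6) & (2,5,5) & (3,3,6) & (3,4,5) & (4,4,4)\\ \hline
 |H_1(Y;\Z)| & 1 & 4 & 5 & 9 & 13 & 16
\end{array}
\]
The first homology of the boundary of a rational homology disk has square order. This excludes \((2,5,5)\) and \((3,4,5)\), and proves (3).

Finally, suppose that \(W\) is a Stein \QHD filling. Then (3) holds, and we let \(F\) be the Milnor fiber of the corresponding polynomial in \eqref{eq:table}. It is simply connected, with \(c_1(F)=0\) and \(\chi(F)=13\). The equality \(\theta(\xi)=-2\) gives \(\sigma(F)=-8\). The closed oriented manifold \(Z=F\cup_Y(-W)\) therefore has signature \(-8\). Since \(W\) is Stein, \(\pi_1(Y)\to\pi_1(W)\) is surjective, so \(Z\) is simply connected.

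The canonical \(\mathrm{spin}^c\) structures of \(F\) and \(W\) both restrict to that of \(\xi\), so they glue to a \(\mathrm{spin}^c\) structure on \(Z\). Its first Chern class vanishes on \(H_2(F;\Q)=H_2(Z;\Q)\). Since \(H^2(Z;\Z)\) is torsion-free, this class is zero. Thus \(Z\) is a closed smooth spin 4-manifold of signature \(-8\), contrary to Rokhlin's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blowdown}]
By Gay--Stipsicz~\cite{GS}, a negative definite configuration of symplectic surfaces meeting positively and \(\omega\)-orthogonally has a neighborhood with convex boundary. By Park--Stipsicz~\cite{PS}, this boundary is contactomorphic to the link of a singularity with the same resolution graph. Let \((W,\lambda)\) be the Liouville \QHD filling given by Theorem~\ref{thm:main} or Theorem~\ref{thm:triangle}. After multiplying \(\lambda\) by a small positive constant, the contact form on the boundary of the neighborhood is \(e^{\phi}\lambda|_{\partial W}\) for a positive function \(\phi\). Attach to \(W\) the region \(0\le\nu\le\phi\) of the symplectization \((\R\times\partial W,\,e^{\nu}\lambda|_{\partial W})\). The two boundary contact forms now agree, and the enlarged domain glues symplectically to the complement of the neighborhood.
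\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Akbulut and R.~Kirby, \emph{Mazur manifolds}, Michigan Math. J. \textbf{26} (1979).

\bibitem{AL} S.~Akbulut and K.~Larson, \emph{Brieskorn spheres bounding rational balls}, Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{ACM} A.~Alfieri, A.~Cavallo, and I.~Matkovi\v{c}, \emph{Brieskorn spheres and rational homology ball symplectic fillings}, preprint, 2026.

\bibitem{BPS} M.~Beke, O.~Plamenevskaya, and L.~Starkston, \emph{An unexpected rational blowdown}, preprint.

\bibitem{BS} M.~Bhupal and A.~I.~Stipsicz, \emph{Weighted homogeneous singularities and rational homology disk smoothings}, Amer. J. Math. \textbf{133} (2011).

\bibitem{Brieskorn} E.~Brieskorn, \emph{Die Hierarchie der 1-modularen Singularit\"aten}, Manuscripta Math. \textbf{27} (1979).

\bibitem{CNP} C.~Caubel, A.~N\'emethi, and P.~Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact 3-manifolds}, Topology \textbf{45} (2006).

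\bibitem{Dolgachev} I.~V.~Dolgachev, \emph{Quotient-conical singularities on complex surfaces}, Funct. Anal. Appl. \textbf{8} (1974).

\bibitem{Durfee} A.~H.~Durfee, \emph{The signature of smoothings of complex surface singularities}, Math. Ann. \textbf{232} (1978).

\bibitem{ET} W.~Ebeling and A.~Takahashi, \emph{Strange duality of weighted homogeneous polynomials}, Compos. Math. \textbf{147} (2011).

\bibitem{EG} J.~B.~Etnyre and M.~Golla, \emph{Symplectic hats}, J. Topol. \textbf{15} (2022).

\bibitem{EOT} J.~B.~Etnyre, B.~Ozbagci, and B.~Tosun, \emph{Symplectic rational homology ball fillings of Seifert fibered spaces}, preprint, 2024.

\bibitem{FS84} R.~Fintushel and R.~J.~Stern, \emph{A \(\mu\)-invariant one homology 3-sphere that bounds an orientable rational ball}, Contemp. Math. \textbf{35} (1984).

\bibitem{FS97} R.~Fintushel and R.~J.~Stern, \emph{Rational blowdowns of smooth 4-manifolds}, J. Differential Geom. \textbf{46} (1997).

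\bibitem{GS} D.~T.~Gay and A.~I.~Stipsicz, \emph{Symplectic surgeries and normal surface singularities}, Algebr. Geom. Topol. \textbf{9} (2009).

\bibitem{Geiges} H.~Geiges, \emph{Examples of symplectic 4-manifolds with disconnected boundary of contact type}, Bull. London Math. Soc. \textbf{27} (1995).

\bibitem{Gompf98} R.~E.~Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. \textbf{148} (1998).

\bibitem{Gompf13} R.~E.~Gompf, \emph{Smooth embeddings with Stein surface images}, J. Topol. \textbf{6} (2013).

\bibitem{Hirzebruch} F.~Hirzebruch, \emph{Hilbert modular surfaces}, Enseign. Math. \textbf{19} (1973).

\bibitem{Karras} U.~Karras, \emph{Deformations of cusp singularities}, Proc. Sympos. Pure Math. \textbf{30}, Part~1 (1977).

\bibitem{Kasuya} N.~Kasuya, \emph{The canonical contact structure on the link of a cusp singularity}, Tokyo J. Math. \textbf{37} (2014).

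\bibitem{Laufer} H.~B.~Laufer, \emph{Taut two-dimensional singularities}, Math. Ann. \textbf{205} (1973).

\bibitem{LMY} T.-J.~Li, C.~Y.~Mak, and K.~Yasui, \emph{Calabi--Yau caps, uniruled caps and symplectic fillings}, Proc. Lond. Math. Soc. \textbf{114} (2017).

\bibitem{Lisca} P.~Lisca, \emph{On symplectic fillings of lens spaces}, Trans. Amer. Math. Soc. \textbf{360} (2008).

\bibitem{MT} T.~E.~Mark and B.~Tosun, \emph{On contact type hypersurfaces in 4-space}, Invent. Math. \textbf{228} (2022).

\bibitem{MNW} P.~Massot, K.~Niederkr\"uger, and C.~Wendl, \emph{Weak and strong fillability of higher dimensional contact manifolds}, Invent. Math. \textbf{192} (2013).

\bibitem{Mitsumatsu} Y.~Mitsumatsu, \emph{Anosov flows and non-Stein symplectic manifolds}, Ann. Inst. Fourier \textbf{45} (1995).

\bibitem{Nakamura} I.~Nakamura, \emph{On surfaces of class \(\mathrm{VII}_0\) with curves}, Invent. Math. \textbf{78} (1984).

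\bibitem{PS} H.~Park and A.~I.~Stipsicz, \emph{Smoothings of singularities and symplectic surgery}, J. Symplectic Geom. \textbf{12} (2014).

\bibitem{SSW} A.~I.~Stipsicz, Z.~Szab\'o, and J.~Wahl, \emph{Rational blowdowns and smoothings of surface singularities}, J. Topol. \textbf{1} (2008).

\end{thebibliography}

\end{document}
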